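\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\N}{{\mathbf N}}

\begin{document}

\begin{center}{\bfseries Subshifts That Double\\
and the Failure of Characteristic Measures\footnote{AMS
Classification (2020): primary 37B10, secondary 37B51, 20F65,
05D40}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3pt}

\section{Introduction}

We construct subshifts that are conjugate to the disjoint union of
two copies of themselves.  We say that such a subshift {\itshape
doubles}.  Thompson's group \(V\) acts on it by automorphisms, and
the action preserves no probability measure.  The construction works
over \(\Z^2\), and over every countable group that has a finitely
generated subgroup that is not virtually cyclic.

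The interest in such subshifts comes from a problem of Frisch and
Tamuz \cite{FT}.  They call a Borel probability measure on a
dynamical system {\itshape characteristic} if it is preserved by
every automorphism of the system.  They ask whether every subshift
over \(\Z\) has a characteristic measure, and they raise the more
general problem of whether there is any countable group with a
subshift that has none.  It is the general problem that we treat.

There are several earlier results on the positive side.  It is shown
in \cite{FT} that a subshift over a finitely generated group has a
characteristic measure if the number \(N(r)\) of its patterns on the
ball of radius \(r\) satisfies
\begin{equation}\label{FTCond}
\liminf_{r\to\infty}\frac{\log N(r)}{r}=0.
\end{equation}
Further classes over \(\Z\) are handled in \cite{CK} and
\cite{CCKP}.  On the negative side, the closest work is that of
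Frisch, Seward and Zucker \cite{FSZ}, who show that every countably
infinite group has a free minimal flow with no characteristic
measure.  Their flows are built over an alphabet that is a Cantor
set.  The difficulty in our setting is to manage with a finite
alphabet.

Our main result (Theorem \ref{MainThm}) is that every countable group
that is not locally virtually cyclic has a subshift that doubles, and
therefore a subshift with no characteristic measure.  Over \(\Z^2\)
the example has \(\log N(r)=O(r)\), so the limit in \eqref{FTCond}
cannot merely be assumed finite.  We also find the limits of doubling.
No subshift over a locally virtually cyclic group doubles (Theorem
\ref{IffThm}), so the groups that allow doubling are completely
determined.  No subshift of finite type over \(\Z^2\) doubles
(Theorem \ref{SFTThm}).

The last two theorems are statements about doubling only.  We do not
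decide here whether characteristic measures always exist over \(\Z\),
or for subshifts of finite type over \(\Z^2\).  Also, a subshift that
doubles is never topologically transitive.

Some of the ideas have been used elsewhere.  Our configuration in
\(\Z^2\) is the H-tree, the standard layout of a binary tree in linear
area \cite{MR}.  The Lov\'asz local lemma is used to build subshifts
on arbitrary groups in \cite{ABT}.  The entropy estimate in Section
\ref{ObstrSec} is a version of the bound of Engebretsen and Sudan
\cite{ES} on the bandwidth needed for broadcasting.

\subsection{A description of the examples} The Cantor set
\(\{0,1\}^\N\) with the trivial action is the disjoint union of two
copies of itself.  One removes the first bit of a sequence
\(c=c_0c_1\cdots\) and uses that bit to name the copy.  This system is
not a subshift, and our task is to write \(c\) on the group, using a
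finite alphabet, so that removing or inserting a first bit is a local
operation.

We write the bit \(c_j\) at every point of a set \(S_j\).  The first
bit can be read locally if every point of the group is near \(S_0\).
It can be removed locally if every point of \(S_j\) is near
\(S_{j+1}\), and a new one can be inserted locally if every point of
\(S_{j+1}\) is near \(S_j\).  The alphabet is finite if there is a
bound on the number of sets \(S_j\) that contain any one point.

One can think of \(S_j\) as the positions at time \(j\) of a crowd of
travelers.  They start out everywhere, they move at bounded speed, and
each site may be occupied at only boundedly many times.  In an
amenable group they can achieve this only by merging, so that the
crowd thins out.  In \(\Z^2\) they follow the branches of the H-tree.
In a group of fast growth we have no such picture, and the meeting
places are chosen at random.

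\section{Conventions, definitions and quoted results}

\subsection{Outline} The absence of a characteristic measure comes
from doubling, and this is explained in Section \ref{DoubleSec}.  A
subshift that doubles comes from a sequence of sets \(S_j\) as above,
which we call a cascade.  That step, and a cascade in \(\Z^2\), are in
Section \ref{CascadeSec}.  By Gromov's theorem, it then remains to find
cascades in groups of superpolynomial growth.  This is most of the
work and occupies Section \ref{GrowthSec}.  The pieces are assembled
in Section \ref{MainSec}, and the obstructions are in Section
\ref{ObstrSec}.

\subsection{Subshifts} Let \(G\) be a countable group and \(A\) a
finite set.  The group acts on \(A^G\) by \((g\cdot x)(h)=x(g^{-1}h)\).
A {\itshape subshift} is a non-empty, closed, invariant subset of
\(A^G\).  A {\itshape conjugacy} is an equivariant homeomorphism, and
an {\itshape automorphism} is a conjugacy of a subshift with itself.
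A map \(\phi\) between subshifts is continuous and equivariant if and
only if there is a finite {\itshape window} \(F\subseteq G\) so that
\((\phi x)(g)\) is a fixed function of \((x(gf))_{f\in F}\).  A
subshift is {\itshape of finite type} if it is defined by forbidding
finitely many finite patterns.

Finite groups count as virtually cyclic.  A group is {\itshape locally
virtually cyclic} if all of its finitely generated subgroups are
virtually cyclic.  The set \(\N\) contains 0.

\subsection{Growth} A finitely generated group is given the left
invariant word metric \(d\) of a finite symmetric generating set.  We
write \(B(x,r)\) and \(\Sigma(x,r)\) for the closed ball and the sphere
of radius \(r\) about \(x\), and \(\gamma(r)\) and \(\sigma(r)\) for
their sizes.  We have
\[\gamma(r+r')\le\gamma(r)\gamma(r'),\qquad
\sigma(r+1)\le\sigma(1)\sigma(r).\]
The growth is {\itshape superpolynomial} if \(\gamma(r)/r^k\to\infty\)
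for every \(k\).  The following is Gromov's theorem \cite{Gr} in the
form given to it by van den Dries and Wilkie \cite{DW}.

\begin{prop}\label{Gromov} A finitely generated group is virtually
nilpotent or has superpolynomial growth. \end{prop}

\subsection{Probability and matchings} The next two facts are in
\cite{AS}.  The first is Chernoff's bound and the second is the
Lov\'asz local lemma.

\begin{prop}\label{Chernoff} If \(Y\) is a finite sum of independent
random variables with values in \(\{0,1\}\) and \(Y\) has mean \(\mu\),
then \(|Y-\mu|>\mu/3\) has probability at most \(2e^{-\mu/27}\).
\end{prop}

\begin{prop}\label{LLL} Consider a finite family of events, each
determined by a specified subset of a family of independent random
variables.  Call two events neighbors if their subsets meet.  Suppose
that each event \(E\) has a weight \(z_E\in(0,1)\) with
\[\Pr(E)\le z_E\prod_{E'}(1-z_{E'}),\]
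where the product is over the neighbors of \(E\).  Then with positive
probability none of the events occurs. \end{prop}

Suppose that the variables take finitely many values and that each
event depends on finitely many of them.  Then compactness shows that an
infinite family of events satisfying the inequalities can also be
avoided.

\begin{lemma}\label{Hall} Let a bipartite graph have sides \(P\) and
\(Q\), and let \(a>0\).  If each vertex of \(P\) has finite degree at
least \(a\), and each vertex of \(Q\) has degree at most \(8a\), then
there is a function \(P\to Q\), at most eight-to-one, that takes each
vertex to a neighbor. \end{lemma}

\begin{proof} Counting edges shows that a finite \(F\subseteq P\) has
at least \(|F|/8\) neighbors.  Replace each vertex of \(Q\) by eight
copies and apply the marriage theorem, which holds for infinite
families of finite sets \cite{Ha}. \end{proof}

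\section{Doubling and Thompson's group \(V\)}\label{DoubleSec}

A subshift \(X\) {\itshape doubles} if there is a conjugacy
\[X\to X\times\{0,1\},\qquad x\mapsto(\lambda(x),\beta(x)),\]
where \(G\) acts trivially on \(\{0,1\}\).  We write the inverse as
\((x,\epsilon)\mapsto\iota_\epsilon(x)\).  Thus a doubling consists of
continuous, equivariant maps \(\lambda\), \(\iota_0\), \(\iota_1\) from
\(X\) to itself and a continuous, invariant map \(\beta:X\to\{0,1\}\)
that satisfy
\begin{equation}\label{DoubleRels}
\lambda\iota_\epsilon(x)=x,\qquad
\beta\iota_\epsilon(x)=\epsilon,\qquad
\iota_{\beta(x)}\lambda(x)=x.
\end{equation}

For a binary word \(w=w_1\cdots w_k\), let
\(\iota_w=\iota_{w_1}\circ\cdots\circ\iota_{w_k}\) and
\(X_w=\iota_w(X)\).  Then
\begin{equation}\label{Cylinders}
X_w=\{x\in X\mid \beta\lambda^{j-1}(x)=w_j
\mbox{ for }1\le j\le k\}.
\end{equation}
Each \(X_w\) is non-empty, clopen and invariant, and is the disjoint
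union of \(X_{w0}\) and \(X_{w1}\).

An element of \(V\) is given by two lists \(u_1,\ldots,u_k\) and
\(v_1,\ldots,v_k\) of binary words, each list being the leaves of a
finite binary tree in some order.  It is the homeomorphism of
\(\{0,1\}^\N\) that replaces the prefix \(u_i\) by \(v_i\).  See
\cite{CFP}.

\begin{prop}\label{NoMeasure} If \(X\) doubles, then \(V\) acts
faithfully on \(X\) by automorphisms and preserves no Borel
probability measure.  In particular, \(X\) has no characteristic
measure. \end{prop}

\begin{proof} Let the element above act on \(X_{u_i}\) by
\(\iota_{v_i}\lambda^{|u_i|}\).  This is a conjugacy from \(X_{u_i}\)
to \(X_{v_i}\), so we get an automorphism of \(X\).  By the last
equation in \eqref{DoubleRels}, it does not change when the pair
\((u_i,v_i)\) is split into the pairs \((u_i0,v_i0)\) and
\((u_i1,v_i1)\).  Thus it depends only on the element of \(V\).  To
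compose two elements, we split until the range list of the first is
the domain list of the second, and this shows that we have an action.
The map \(x\mapsto(\beta\lambda^j(x))_{j\in\N}\) carries \(X\) onto
\(\{0,1\}^\N\) and commutes with \(V\), so the action is faithful.

One element of \(V\) exchanges \(X_0\) and \(X_1\), and another
permutes \(X_0\), \(X_{10}\) and \(X_{11}\) cyclically.  A probability
measure preserved by the first gives \(X_0\) measure \(1/2\), and one
preserved by the second gives it measure \(1/3\). \end{proof}

\section{Cascades}\label{CascadeSec}

Let \(H\) be a finitely generated group and \(C\) a positive integer.
A {\itshape cascade} in \(H\) with constant \(C\) is a sequence
\(S_0,S_1,\ldots\) of subsets of \(H\) with the following properties.
\begin{enumerate}
\item[(a)] Every point of \(H\) is within distance \(C\) of \(S_0\).
\item[(b)] Every point of \(S_j\) is within distance \(C\) of
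\(S_{j+1}\), and every point of \(S_{j+1}\) is within distance \(C\) of
\(S_j\).
\item[(c)] No point of \(H\) lies in \(S_j\) for more than \(C\) values
of \(j\).
\end{enumerate}
A {\itshape finite cascade} is a finite sequence \(S_0,\ldots,S_J\)
with the same properties, where (b) is required for \(j<J\).

\begin{lemma}\label{Compact} If \(H\) has arbitrarily long finite
cascades with constant \(C\), then it has a cascade with constant
\(C\). \end{lemma}

\begin{proof} Take finite cascades whose lengths tend to infinity, and
pass to a subsequence in which the \(j\)-th sets converge pointwise for
each \(j\).  Balls are finite, so (a)--(c) hold in the limit.
\end{proof}

\subsection{The subshift of a cascade}

\begin{prop}\label{CascadeShift} If a countable group \(G\) has a
finitely generated subgroup \(H\) with a cascade, then some subshift
over \(G\) doubles. \end{prop}

\begin{proof} Let \((S_j)\) be a cascade in \(H\) with constant \(C\),
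and let \(B\) be the ball of radius \(C\) about the identity in \(H\).
Let \(T\) be a set of representatives for the cosets \(tH\), and put
\(S'_j=TS_j\).

A {\itshape slot} is a pair \((g,i)\) with \(g\in G\) and \(1\le i\le
C\).  If the indices \(j\) with \(g\in S'_j\) are \(j_1<\cdots<j_k\),
then \(k\le C\) by (c).  We say that \((g,i)\) has {\itshape age}
\(j_i\) if \(i\le k\), and is {\itshape empty} if \(i>k\).  An
{\itshape address} is an element \((b,i')\) of
\(B\times\{1,\ldots,C\}\), and at the site \(g\) it refers to the slot
\((gb,i')\).  Fix an ordering of the addresses.

For a slot \((g,i)\) of age \(j\), the {\itshape forward address} is
the first address that refers at \(g\) to a slot of age \(j+1\).  If
\(j>0\), the {\itshape backward address} is the first that refers at
\(g\) to a slot of age \(j-1\).  These exist by (b).  If \(j=0\), the
backward address is a special mark \(*\).

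A letter of our alphabet \(A\) is a list of \(C\) entries.  An entry is
either blank or a triple consisting of a bit, an address, and an
address or \(*\).  For \(c\in\{0,1\}^\N\), define \(x_c\in A^G\) as
follows.  The \(i\)-th entry of \(x_c(g)\) is blank if \((g,i)\) is
empty.  If \((g,i)\) has age \(j\), then the entry consists of \(c_j\)
and the forward and backward addresses of the slot.  Let \(X\) be the
closure of the set of all \(g\cdot x_c\).

We define four maps on \(A^G\).  The map \(\lambda\) replaces the bit
in each non-blank entry by the bit found at its forward address.  The
map \(\iota_\epsilon\) replaces it by the bit found at its backward
address, or by \(\epsilon\) if that address is \(*\).  The value of
\(\beta\) is the bit in the first entry marked \(*\) among those
referred to at the identity.  In each case we use 0 if the required
bit is missing.  All four maps are continuous, and \(\lambda\),
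\(\iota_0\) and \(\iota_1\) are equivariant.

By construction, and by (a) for the last equation, we have
\[\lambda(x_c)=x_{c_1c_2\cdots},\qquad
\iota_\epsilon(x_c)=x_{\epsilon c_0c_1\cdots},\qquad
\beta(g\cdot x_c)=c_0.\]
So the dense subset of \(X\) formed by the \(g\cdot x_c\) is preserved
by \(\lambda\), \(\iota_0\) and \(\iota_1\).  On that subset \(\beta\)
is invariant and \eqref{DoubleRels} holds.  By continuity the same is
true of \(X\). \end{proof}

\subsection{A cascade in \(\Z^2\)} For \(n\ge0\) and \(0\le i\le2^n\),
let
\[I(n,i)=\{x\in\Z\mid x\equiv\pm(2^n+i)\pmod{2^{n+2}}\}.\]
The set \(I(n,0)\) consists of the odd multiples of \(2^n\), and
\(I(n,2^n)=I(n+1,0)\).  For fixed \(n\) the sets \(I(n,i)\) are
pairwise disjoint, and each of \(I(n,i)\) and \(I(n,i+1)\) lies within
distance 1 of the other.

\begin{prop}\label{PlaneCascade} The group \(\Z^2\) has a cascade.
\end{prop}

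\begin{proof} We list sets in rounds \(n=0,1,\ldots\).  Round \(n\)
consists of the sets
\[I(n,i)\times I(n,0),\qquad i=0,\ldots,2^n-1,\]
followed by the sets
\[I(n+1,0)\times I(n,i),\qquad i=0,\ldots,2^n-1.\]
The first set in the list consists of the points with both coordinates
odd, and consecutive sets lie within distance 1 of each other.  If
\((x,y)\) is in a set of the first kind, then \(y\) determines \(n\),
and then \(x\) determines \(i\).  If it is in a set of the second kind,
then \(x\) determines \(n\), and then \(y\) determines \(i\).  Thus
(a)--(c) hold with \(C=2\). \end{proof}

\section{Groups of superpolynomial growth}\label{GrowthSec}

In this section \(H\) is a finitely generated group of superpolynomial
growth.  The travelers will gather successively at sets of density
about \(2^{-n}\), moving from one set to the next along geodesics.  We
must bound the number of these geodesics through a point.  Geodesics
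with comparable values of \(n\) are controlled by the local lemma.
Those with very different values of \(n\) are kept apart by discarding
a few.

\subsection{Scales and links} The function \(\sigma\) is unbounded.
For \(n\ge1\), let \(R_n\) be the least \(r\) with \(\sigma(r)\ge3^n\).
Put
\[\sigma_n=\sigma(R_n),\qquad D_n=2^{-n-1}\sigma_n,\]
and for \(n\ge60\) put \(\rho_n=6R_{\lfloor n/60\rfloor}\).  The
sequences \(R_n\) and \(\rho_n\) are non-decreasing and tend to
infinity, and
\begin{equation}\label{SphereSize}
3^n\le\sigma_n\le\sigma(1)3^n,\qquad D_n\ge\tfrac12(3/2)^n.
\end{equation}

\begin{lemma}\label{Scales} We have \(\log R_n=o(n)\).  For all large
\(n\) we have \(\gamma(R_n)\le4^n\), \(\rho_n\le R_n\) and
\begin{equation}\label{LinkSum}
\gamma(\rho_n)\sum_{m\ge n}\sigma_m(R_m+1)4^{-m}\le(0.9)^n.
\end{equation}
\end{lemma}

\begin{proof} The choice of \(R_n\) gives \(\gamma(R_n-1)\le R_n3^n\).
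For each \(k\), the left side exceeds \(R_n^{k+1}\) once \(n\) is
large.  Thus \(\log R_n=o(n)\), and
\(\gamma(R_n)\le(R_n+\sigma(1))3^n\le4^n\) for large \(n\).  It follows
that for large \(n\)
\[\gamma(\rho_n)\le\gamma(R_{\lfloor n/60\rfloor})^6\le4^{n/10}
<3^n\le\gamma(R_n),\]
and so \(\rho_n\le R_n\).  By \eqref{SphereSize}, the sum in
\eqref{LinkSum} is at most \((3/4)^ne^{o(n)}\).  Since
\(4^{1/10}\cdot3/4<0.87\), we get \eqref{LinkSum}. \end{proof}

For each \(h\in H\), fix a geodesic from the identity to \(h\).  A
{\itshape link of level \(n\)} is a triple \((u,v,n)\) with \(u,v\in
H\) and \(d(u,v)=R_n\).  Its {\itshape path} is the translate by \(u\)
of the fixed geodesic to \(u^{-1}v\), regarded as a sequence of
\(R_n+1\) vertices.  Its {\itshape ends} are the two elements \((u,n)\)
and \((v,n+1)\) of \(H\times\N\).  A link {\itshape meets} a subset of
\(H\) if its path does.  A link of level \(n\) through a given point is
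determined by \(u^{-1}v\) and by the position of the point on the path,
so there are exactly \(\sigma_n(R_n+1)\) such links.

Given subsets \(P_n\) of \(H\), we say that the link \((u,v,n)\) is
{\itshape present} if \(u\in P_n\) and \(v\in P_{n+1}\).

\subsection{The meeting places}

\begin{lemma}\label{RandomSets} There is an integer \(K\) so that for
every sufficiently large \(n_0\) there are sets \(P_n\subseteq H\),
\(n\ge n_0\), for which the following hold for all \(x\in H\) and
\(n\ge n_0\).
\begin{enumerate}
\item[(i)] We have \(\frac43D_n\le|P_n\cap\Sigma(x,R_n)|\le\frac83D_n\)
and \(|P_{n+1}\cap\Sigma(x,R_n)|\ge\frac23D_n\).
\item[(ii)] There do not exist \(K\) present links, no two sharing an
end, that have levels in \([n,60n]\) and meet \(B(x,\rho_n)\).
\end{enumerate}
\end{lemma}

\begin{proof} Take \(n_0\) large enough that the estimates of Lemma
\ref{Scales} hold for \(n\ge n_0\).  For each \((h,n)\) with \(n\ge
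n_0\), put \(h\) in \(P_n\) with probability \(2^{-n}\), with all
choices independent.  Let \(E_1(x,n)\) and \(E_2(x,n)\) be the events
that (i) and (ii), respectively, fail at \((x,n)\).

The two counts in (i) have means \(2D_n\) and \(D_n\).  Proposition
\ref{Chernoff} gives
\[\Pr(E_1(x,n))\le4e^{-D_n/27}.\]
A link of level \(m\) is present with probability \(2^{-2m-1}\), and at
most \(\gamma(\rho_n)\sigma_m(R_m+1)\) links of level \(m\) meet
\(B(x,\rho_n)\).  Links that share no ends are present independently.
Summing over all \(K\)-tuples of such links and using \eqref{LinkSum},
we get
\[\Pr(E_2(x,n))\le(0.9)^{Kn}.\]

Both events at \((x,n)\) are determined by the choices at those
\((h,m)\) with \(n\le m\le61n\) and \(d(x,h)\le2R_{60n}\).  If an event
at \((x',n')\) is a neighbor of an event at \((x,n)\), then
\[n/61\le n'\le61n,\qquad d(x,x')\le4R_{3660n}.\]
So an event at \((x,n)\) has at most
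\[2\cdot61n\cdot\gamma(R_{3660n})^4\le122n\cdot4^{14640n}\le L^n\]
neighbors, where \(L=4^{15000}\).  Note that \(L\) does not depend on
\(K\).

Give each event at \((x,n)\) the weight \((2L)^{-61n}\).  Each of its
neighbors has weight at most \((2L)^{-n}\).  These weights add up to at
most \(1/2\), so the product in Proposition \ref{LLL} is at least
\(1/2\).  It thus suffices that both events at \((x,n)\) have
probability at most \(\frac12(2L)^{-61n}\).  For \(E_2\) this holds if
we choose \(K\) with \((0.9)^K\le\frac12(2L)^{-61}\).  For \(E_1\) it
holds once \(n_0\) is large, by \eqref{SphereSize}.  Proposition
\ref{LLL} and the remark that follows it now give an outcome in which
none of the events occurs. \end{proof}

\subsection{Choosing the links}

\begin{prop}\label{GrowthCascade} Every finitely generated group of
superpolynomial growth has a cascade. \end{prop}

\begin{proof} Let \(K\) be as in Lemma \ref{RandomSets} and put
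\(M=17K\).  Take \(n_0\) large enough for Lemmas \ref{Scales} and
\ref{RandomSets}, and so that
\begin{equation}\label{FewLost}
M^2(6R_{n+1}+1)\le D_n/3\qquad\mbox{for all }n\ge n_0.
\end{equation}
This is possible by \eqref{SphereSize} since \(\log R_n=o(n)\).  Fix
sets \(P_n\) as in Lemma \ref{RandomSets}, and let \(N>n_0\).

We define sets \(Q_n\subseteq P_n\) for \(n=N,N-1,\ldots,n_0\) so that
\begin{equation}\label{Lost}
|(P_n\setminus Q_n)\cap B(x,R_n)|\le M^2(6R_n+1)
\qquad\mbox{for all }x\in H.
\end{equation}
Along the way some links are declared {\itshape chosen}, and some of
the chosen links are declared {\itshape kept}.  We start with
\(Q_N=P_N\), and no link of level \(N\) or more is chosen.

Suppose that \(n\ge n_0\) and that \(Q_{n+1}\) has been defined and
satisfies \eqref{Lost}.  Join \(u\in P_n\) to \(v\in Q_{n+1}\) when
\(d(u,v)=R_n\).  By (i), \eqref{Lost} and \eqref{FewLost}, each \(u\)
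has degree at least \(D_n/3\).  By (i), each \(v\) has degree at most
\(8D_n/3\).  Lemma \ref{Hall} gives a function \(p_n:P_n\to Q_{n+1}\),
at most eight-to-one, with \(d(u,p_n(u))=R_n\).  The chosen links of
level \(n\) are the links \((u,p_n(u),n)\).  Such a link is kept if its
path is at distance greater than \(\rho_n\) from the path of every kept
link of level greater than \(60n\).  We let \(Q_n\) be the set of those
\(u\in P_n\) whose link is kept.

To verify \eqref{Lost} we make two observations about the links that
have been chosen so far.

\smallskip
(1) {\itshape For \(m\ge n_0\) and \(y\in H\), fewer than \(M\) chosen
links with levels in \([m,60m]\) meet \(B(y,\rho_m)\).}

An element of \(H\times\N\) is an end of at most nine chosen links, so
a chosen link shares an end with at most sixteen others.  From any
\(17K\) chosen links we can therefore pick \(K\) of which no two share
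an end.  Chosen links are present, so (1) follows from (ii).

\smallskip
(2) {\itshape If \(m_0\ge n_0\) and \(F\subseteq H\) has diameter at
most \(\rho_{m_0}\), then fewer than \(M\) kept links of level at least
\(m_0\) meet \(F\).}

If there are such links, take one whose level \(m\) is least, and let
\(y\in F\) be on its path.  Then \(F\subseteq B(y,\rho_m)\).  Since this
link was kept, no kept link of level greater than \(60m\) meets \(F\).
So all of the links in question have levels in \([m,60m]\), and (1)
applies.

\smallskip
Now let \(u\in(P_n\setminus Q_n)\cap B(x,R_n)\).  The path of its link
lies in \(B(x,2R_n)\) and passes within \(\rho_n\le R_n\) of a point
\(y\) on a kept link of level greater than \(60n\).  Thus \(y\in
B(x,3R_n)\).  This ball has diameter at most \(6R_n=\rho_{60n}\), so by
(2) it is met by fewer than \(M\) kept links of level greater than
\(60n\).  A geodesic has at most \(6R_n+1\) vertices in the ball.  Hence
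there are at most \(M(6R_n+1)\) possibilities for \(y\).  By (1), each
of them accounts for fewer than \(M\) points \(u\).  This proves
\eqref{Lost} and completes the induction.

Place a traveler at each point of \(Q_{n_0}\).  A traveler at \(u\in
Q_n\) with \(n<N\) moves at unit speed along the kept link from \(u\)
to \(p_n(u)\in Q_{n+1}\), and then continues in the same way.  All
links of level \(n\) have length \(R_n\), so all travelers begin level
\(n\) at the same time.  Let \(S_j\) be the set of their positions at
time \(j\), for \(0\le j\le R_{n_0}+\cdots+R_{N-1}\).

By (i), \eqref{Lost} and \eqref{FewLost}, every sphere of radius
\(R_{n_0}\) meets \(S_0=Q_{n_0}\).  Consecutive sets \(S_j\) lie within
distance 1 of each other.  A kept link and a point on its path
determine the time at which a traveler on that link is at that point.
By (2), with \(F\) a single point and \(m_0=n_0\), fewer than \(M\) kept
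links pass through any point.  So each point lies in \(S_j\) for fewer
than \(M\) values of \(j\).

We have a finite cascade with constant \(\max(M,R_{n_0})\).  The
constant does not depend on \(N\), and Lemma \ref{Compact} finishes the
proof. \end{proof}

\section{Subshifts with no characteristic measure}\label{MainSec}

\begin{thm}\label{MainThm} Let \(G\) be a countable group that is not
locally virtually cyclic.  Then there is a subshift \(X\) over \(G\)
that is conjugate to \(X\times\{0,1\}\).  Its automorphism group
contains Thompson's group \(V\), and it has no characteristic measure.
\end{thm}

\begin{proof} Let \(H\) be a finitely generated subgroup of \(G\) that
is not virtually cyclic.  If \(H\) has superpolynomial growth, then it
has a cascade by Proposition \ref{GrowthCascade}.

Otherwise, Proposition \ref{Gromov} says that \(H\) is virtually
nilpotent, so it has a torsion free nilpotent subgroup \(H'\) of finite
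index, and \(H'\) is not cyclic.  If \(H'\) is abelian, then it
contains \(\Z^2\).  If it is not, then a non-trivial central element and
a non-central element generate a copy of \(\Z^2\), since the quotient of
\(H'\) by its center is torsion free.  By Proposition
\ref{PlaneCascade}, this subgroup has a cascade.

In both cases the theorem follows from Propositions \ref{CascadeShift}
and \ref{NoMeasure}. \end{proof}

The product of a subshift that doubles with any subshift also doubles.
Every countably infinite group acts freely on some subshift \cite{GJS}.
So the action of \(G\) in Theorem \ref{MainThm} can be taken to be
free.

The next proposition is to be compared with \eqref{FTCond}.

\begin{prop} There is a subshift over \(\Z^2\) with no characteristic
measure for which \(\log N(r)=O(r)\). \end{prop}

\begin{proof} Let \(X\) be built by Proposition \ref{CascadeShift} from
the cascade of Proposition \ref{PlaneCascade}.  We count the patterns
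that the \(x_c\) show on squares of side \(2^n\).

A point with neither coordinate divisible by \(2^n\) belongs only to
sets from rounds before round \(n\).  There are fewer than \(2^{n+1}\)
such sets, and each is invariant under \(2^{n+1}\Z^2\).  Thus, at a site
with neither coordinate within 2 of a multiple of \(2^n\), the letter of
\(x_c\) depends only on the site modulo \(2^{n+1}\) and on the first
\(2^{n+1}\) bits of \(c\).  A square of side \(2^n\) has at most
\(10\cdot2^n\) other sites.  So the number of patterns is at most
\(4^{n+1}\cdot2^{2^{n+1}}\cdot|A|^{10\cdot2^n}\). \end{proof}

\section{Obstructions to doubling}\label{ObstrSec}

\subsection{An entropy estimate} Both obstructions rest on the fact
that a line does not have room to display the \(j\)-th bit in every
interval of length proportional to \(j\).

\begin{lemma}\label{Harmonic} Let \(A\) be a finite set and \(C\) a
positive integer.  There is no family of subshifts \(Y_w\subseteq
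A^\Z\), indexed by the binary words, so that for each \(w\) the
subshifts \(Y_{w0}\) and \(Y_{w1}\) are contained in \(Y_w\) and have no
word of length \(C(|w|+1)\) in common. \end{lemma}

\begin{proof} For a shift invariant probability measure \(\mu\) on
\(A^\Z\), let \(h_\ell(\mu)\) be the Shannon entropy, in bits, of a block
of \(\ell\) consecutive letters, divided by \(\ell\).  This lies between
0 and \(\log_2|A|\).  It is non-increasing in \(\ell\), since it is the
average of the conditional entropies of each letter of the block given
the earlier ones, and these are non-increasing by invariance.

Suppose that the family exists, and fix \(J\).  For \(|w|=J\), choose an
invariant probability measure \(\mu_w\) on \(Y_w\).  For shorter words
put \(\mu_w=\frac12(\mu_{w0}+\mu_{w1})\), so that \(\mu_w\) is always
carried by \(Y_w\).  If \(|w|=j-1<J\), then \(\mu_{w0}\) and \(\mu_{w1}\)
are carried by disjoint sets of words of length \(Cj\).  Thus
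\[h_{Cj}(\mu_w)=\tfrac12h_{Cj}(\mu_{w0})+\tfrac12h_{Cj}(\mu_{w1})
+\frac1{Cj}.\]
Let \(a_j\) be the average of \(h_{C(j+1)}(\mu_w)\) over the words of
length \(j\).  Monotonicity gives \(a_{j-1}\ge a_j+1/(Cj)\).  Hence
\[\log_2|A|\ge a_0\ge\sum_{j=1}^J\frac1{Cj},\]
and this fails for large \(J\). \end{proof}

\subsection{Locally virtually cyclic groups}

\begin{thm}\label{IffThm} A countable group has a subshift that doubles
if and only if it is not locally virtually cyclic. \end{thm}

\begin{proof} One direction is Theorem \ref{MainThm}.  Suppose that
\(G\) is locally virtually cyclic and that \(X\subseteq A^G\) doubles.
Let \(F\) be a finite set containing the identity that is a window for
\(\lambda\) and so that \(\beta(x)\) depends only on \(x|_F\).  Then
\(\beta\lambda^{j-1}(x)\) depends only on the restriction of \(x\) to
\(F^j\).  By \eqref{Cylinders}, points in the sets \(X_w\) for distinct
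words of length \(j\) have distinct restrictions to \(F^j\).  In
particular, the group \(H\) generated by \(F\) is infinite.

Write \(H=\langle t\rangle T\), where \(t\) has infinite order and \(T\)
is a finite set of coset representatives containing the identity.  There
is a \(k\) with \(TF\subseteq\{t^if\mid|i|\le k,\ f\in T\}\), and then
\[F^j\subseteq\{t^if\mid|i|\le kj,\ f\in T\}.\]
Define \(\pi:X\to(A^T)^\Z\) by \(\pi(x)_i=(x(t^if))_{f\in T}\).  The sets
\(Y_w=\pi(X_w)\) are subshifts over \(\Z\).  If \(|w|=j-1\) and
\(Y_{w0}\) and \(Y_{w1}\) shared a word of length \(2kj+1\), then after
translating by powers of \(t\) we would have points of \(X_{w0}\) and
\(X_{w1}\) that agree on \(F^j\).  So they share no such word, and this
contradicts Lemma \ref{Harmonic} with \(C=2k+1\). \end{proof}

\subsection{Finite type in the plane}

\begin{thm}\label{SFTThm} No subshift of finite type over \(\Z^2\)
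doubles. \end{thm}

\begin{proof} Suppose that \(X\subseteq A^{\Z^2}\) is of finite type and
doubles.  Write \(U(p,k)=p+[-k,k]^2\).  Choose \(r\ge1\) so that the
forbidden patterns of \(X\) fit in \(U(0,r)\), and so that \((\lambda
x)(0)\) and \(\beta(x)\) depend only on the restriction of \(x\) to
\(U(0,r)\).  Extend these two local rules arbitrarily to all patterns.
Then \(\lambda\) is defined on all of \(A^{\Z^2}\).  Let \(\beta_p(z)\)
be the value of the rule for \(\beta\) on the pattern that \(z\) shows on
\(U(p,r)\).  For \(x\in X\) we have \(\beta_p(x)=\beta(x)\) for all \(p\).

Say that \(z\) is {\itshape legal at \(p\)} if its pattern on \(U(p,r)\)
occurs in \(X\).  A configuration that is legal everywhere is in \(X\).
By compactness there is an \(s\) so that a configuration \(z\) that is
legal at all points of \(U(p,s)\) agrees on \(U(p,2r)\) with a point of
\(X\).  For such a \(z\), the configuration \(\lambda z\) is legal at
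\(p\), and \(\beta_q(z)=\beta_p(z)\) for all \(q\) adjacent to \(p\).
Induction gives the following for \(j\ge1\) and \(k\ge0\).

\smallskip
(\(*\)) {\itshape If \(z\) is legal at all points of \(U(0,k+sj)\), then
\(\beta_p(\lambda^{j-1}z)\) has the same value for all \(p\in U(0,k)\).}

\smallskip
Let \(|w|=j-1\), and put \(k=rj\) and \(m=k+sj+r\).  Suppose that \(x\in
X_{w0}\) and \(x'\in X_{w1}\) agree on \([-m,m]\times[-r,r]\).  Let \(z\)
equal \(x\) on the rows of height at least 0 and equal \(x'\) on the other
rows.  For \(p\in U(0,k+sj)\), the restriction of \(z\) to \(U(p,r)\) is
that of \(x\) if \(p\) has height at least 0, and is that of \(x'\)
otherwise.  So (\(*\)) applies to \(z\).

However, \(\beta_p(\lambda^{j-1}z)\) depends only on the restriction of
\(z\) to \(U(p,k)\).  For \(p=(0,k)\) this restriction is that of \(x\),
and the value is 0 by \eqref{Cylinders}.  For \(p=(0,-k)\) it is that of
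\(x'\), and the value is 1.  So no such \(x\) and \(x'\) exist.

Let \(Y_w\) be the set of restrictions of points of \(X_w\) to
\(\Z\times[-r,r]\), regarded as a subshift over \(\Z\) with alphabet
\(A^{2r+1}\).  We have shown that \(Y_{w0}\) and \(Y_{w1}\) share no word
of length \(2m+1\).  Since \(2m+1\le(4r+2s+1)j\), this contradicts Lemma
\ref{Harmonic}. \end{proof}

\end{document}
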